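\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\En}{\mathcal E}
\newcommand{\He}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\hh}{\mathfrak h}
\newcommand{\dt}{\partial_t}
\newcommand{\id}{{\rm Id}}
\newcommand{\eps}{\varepsilon}

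\title[Global ill-posedness for ideal MHD]{Global ill-posedness of
current-vortex sheets in ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded weak solutions of the three-dimensional ideal incompressible
MHD system which satisfy the local energy inequality. We prove that every
nonconstant Riemann datum has infinitely many of them, however strong the
magnetic field is. On the torus, such solutions lead in finite time from any
piecewise constant planar current-vortex sheet with nonzero magnetic helicity to
every smooth state with the same helicity and smaller energy, including the
Woltjer--Taylor minimizers. The same holds for explicit steady states of class
$C^\alpha$, for each $\alpha<1$, and for an $L^2$-dense set of data.
\end{abstract}

\maketitle

\section{Introduction}

The velocity $u$, the magnetic field $B$ and the total pressure $\Pi$ of a
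perfectly conducting, inviscid and incompressible fluid obey the system
\begin{equation}\label{eq:MHD}
\left\{\begin{array}{l}
\dt u+\div(u\otimes u-B\otimes B)+\nabla\Pi=0\\
\dt B+\curl(B\times u)=0\\
\div u=\div B=0\\
(u,B)(0,\cdot)=(u^0,B^0)\,.
\end{array}\right.
\end{equation}
We work in $\R^3$ or in $\T^3=\R^3/\Z^3$ and write $Z=(u,B)$. A bounded weak
solution is called \emph{admissible} if it nowhere creates energy:
\begin{equation}\label{eq:energy}
\dt\frac{|Z|^2}{2}+\div\left[\Big(\frac{|Z|^2}{2}+\Pi\Big)u-(u\cdot B)B\right]\le0\,.
\end{equation}
The inequality is imposed up to the initial time, see Definition \ref{d:adm}.

The simplest discontinuous data are the Riemann data
\begin{equation}\label{eq:R}
Z^0(x)=\left\{\begin{array}{ll}(u_-,B_-)&\mbox{if }x_3<0\\
(u_+,B_+)&\mbox{if }x_3>0,\end{array}\right.
\end{equation}
where the constant vectors $u_+-u_-$ and $B_+-B_-$ are \emph{horizontal}, that is,
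orthogonal to $e_3$. When $B_\pm$ are horizontal too, \eqref{eq:R} is a planar
\emph{current-vortex sheet}. The magnetic field is known to stabilize such
sheets: under the Syrovatskii condition, which holds if $B_+$ and $B_-$ are not
parallel and $|u_+-u_-|$ is small, the free boundary problem is locally well posed
in Sobolev spaces \cite{SWZ}. It is natural to ask whether this
stabilization also gives uniqueness among admissible solutions. It never does.

\begin{theorem}\label{t:main}
Every nonconstant datum \eqref{eq:R} has infinitely many admissible solutions on
$[0,\infty[\times\R^3$. They agree with $Z^0$ outside a wedge $\{|x_3|\le Ct\}$
and dissipate energy at a constant positive rate per unit area.
\end{theorem}

The theorem covers, for instance, a fluid at rest in which $B$ has constant
length and turns by an arbitrarily small angle across the plane.

On the torus we can describe how far the nonuniqueness goes. A \emph{state} is a
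pair $Z$ of divergence-free fields on $\T^3$ with mean zero. Its energy and its
magnetic helicity are
\[
\En(Z)=\frac12\int|Z|^2,\qquad \He(B)=\int B\cdot\curl^{-1}B\,.
\]
Along an admissible solution $\En$ cannot increase, and $\He$ is constant because
the solution is bounded (see \cite{KL} and \cite[Theorem 2.2]{FLS1}). By Fourier
expansion $\En\ge\pi|\He|$, with equality exactly when $u=0$ and
$\curl B=\pm2\pi B$. These minimizers are the \emph{Taylor states}, towards which
a turbulent plasma should relax according to Woltjer \cite{W} and Taylor
\cite{T}.

We call a state $Z^0$ a \emph{singular planar state} if it is horizontal, depends
only on $x_3$, and fails to be smooth precisely on a finite nonempty set of planes
$\{x_3=z_j\}$, near each of which
\begin{equation}\label{eq:power}
Z^0=Z_{j,\pm}\,|x_3-z_j|^{\alpha_j}\quad\mbox{for }\pm(x_3-z_j)>0,
\qquad 0\le\alpha_j<1,
\end{equation}
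with constants $Z_{j,\pm}$. All these states are steady solutions of
\eqref{eq:MHD}. They include every nonzero piecewise constant horizontal state
depending on $x_3$. We say that a solution \emph{reaches} a smooth state $Z^1$ if,
from some finite time $T$ on, it is the classical solution with value $Z^1$ at
time $T$, on any prescribed compact interval of existence of the latter. If $Z^1$
is steady we require this on $[T,\infty[$.

\begin{theorem}\label{t:reach}
Let $Z^0$ be a singular planar state and $h=\He(B^0)$.
\begin{itemize}
\item[(i)] Every Taylor state of helicity $h$ is reached by infinitely many
admissible solutions with datum $Z^0$.
\item[(ii)] If $h\neq0$, the same is true for every smooth state $Z^1$ with
$\He(B^1)=h$ and $\En(Z^1)<\En(Z^0)$.
\end{itemize}
\end{theorem}

Apart from the borderline case of equal energies, the conditions in (ii) are
necessary. If we modify $(0,(\cos2\pi x_3,\sin2\pi x_3,0))$ near one plane so that
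\eqref{eq:power} holds, and restore the mean elsewhere, we obtain the following.

\begin{corol}\label{c:holder}
For every $\alpha\in]0,1[$ there is a steady state in $C^\alpha(\T^3)$, with $u^0=0$,
with nonzero helicity and smooth outside one plane, for which both conclusions of
Theorem \ref{t:reach} hold.
\end{corol}

The range of exponents is optimal: by the usual relative energy estimate, a
Lipschitz steady state is the only admissible solution with its own datum.
Symmetry of the datum, on the other hand, is not essential.

\begin{theorem}\label{t:dense}
The bounded states with nonzero helicity for which both conclusions of Theorem
\ref{t:reach} hold are dense among the $L^2$ states.
\end{theorem}

We do not claim that our solutions are limits of viscous and resistive ones, and
we do not know whether (ii) holds for $h=0$.

\subsection{$h$-principle and the MHD equations}
The method goes back to De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}, and was first
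applied to a vortex sheet by Sz\'ekelyhidi \cite{Sz}. Our starting point is the
work of Chiodaroli, De Lellis and Kreml \cite{CDK} on gas dynamics. They replace a
discontinuity by a \emph{fan subsolution}, check the local energy inequality on
that simple object, and then add oscillations inside the fan without altering the
energy balance. For later results on vortex sheets see \cite{MS} in the
incompressible case and \cite{KS,Ho} in the compressible one. Self-similar
subsolutions for power-law data appear in \cite{Me}, and the energy flux is
treated as an independent unknown in \cite{GK,Mar}.

For \eqref{eq:MHD}, symmetric nonconservative solutions were found in \cite{BLN},
and unbounded solutions with varying helicity in \cite{BBV}. Closest to the present
paper are the works of Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS1,FLS2}. They
identify the orthogonality $E\cdot B=0$ of the electric and magnetic fields as the
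relaxed form of Ohm's law. From piecewise constant fields with this property they
obtain bounded solutions of helicity $h$ whose energy is any continuous function
larger than a geometric constant times $|h|$. H\"older continuous nonconservative
solutions are constructed in \cite{EPP,GS1,GS2}. To our knowledge, these works
neither give nonuniqueness under \eqref{eq:energy} for a prescribed datum, nor
determine which states can be reached under that constraint. The conservation of
helicity in the ideal limit, which is one half of Taylor's theory, was proved in
\cite{FL}. Theorem \ref{t:reach}(i) shows that the other half, relaxation to the
minimizer, can occur within admissible ideal MHD. Further sources are credited
where they are used.

\section{Ideas of the proof and plan of the paper}

\subsection{Subsolutions}
In Section \ref{s:sub} we relax \eqref{eq:MHD}--\eqref{eq:energy} to a linear
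system, supplemented by $E\cdot B=0$ and by a strict inequality. Roughly, the
inequality says that the turbulent energy exceeds the errors in the momentum
equation and in Ohm's law. In Section \ref{s:CI} we show that each subsolution
produces infinitely many solutions with the same energy dissipation.

\subsection{The fan}
Spreading a jump over a layer of width $\kappa t$ releases energy of order one per
unit volume and causes errors of order $\kappa$. A slow fan therefore has enough
energy. The obstacle is the constraint $E\cdot B=0$. For horizontal fields $B$
depending on $(t,x_3)$ only, it forces the direction of $B$ to be transported
wherever $B\ne0$, so that field lines of different directions cannot merge.

We thus construct a fan for which only the \emph{integral} of $E\cdot B$ vanishes,
and correct it afterwards. In Section \ref{s:fill} we prove that two fields with
equal helicity which differ only in a ball are joined by fields with $E\cdot B=0$,
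with scale-invariant bounds. In Section \ref{s:rec} we combine many such moves to
enforce the pointwise constraint at a small cost in energy. Applying this on one
dyadic time interval and rescaling, we obtain in Section \ref{s:fan} a bounded,
discretely self-similar fan, and with it Theorem \ref{t:main}.

\subsection{Reachable states}
On the torus the released energy can be spread everywhere, and it then pays for
small forces acting on the averaged fields. In Section \ref{s:steer} we show that
arbitrarily small forces suffice to join any two smooth states with the same nonzero
helicity without crossing a given higher energy level. Theorems \ref{t:reach} and
\ref{t:dense} are deduced in Section \ref{s:end}.

\section{Subsolutions}\label{s:sub}

\subsection{Admissible solutions}
Consider $W=(B,E,u,M,e,Q)$, where $M$ is a symmetric matrix, $e$ is a scalar and
the other entries are vectors, and the linear system
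\begin{equation}\label{eq:lin}
\begin{gathered}
\div B=0,\quad \dt B+\curl E=0,\quad \div u=0,\quad \dt u+\div M=0,\\
\dt e+\div Q\le0\,.
\end{gathered}
\end{equation}
When the last relation is an equality we speak of the \emph{homogeneous system}.
Define a vector $N$, a symmetric matrix $R$, a scalar $\Pi$ and a vector $q$ by
\begin{equation}\label{eq:defects}
\begin{gathered}
N=E-B\times u,\qquad R+\Pi\,\id=M-u\otimes u+B\otimes B,\qquad \tr R=2e-|Z|^2,\\
q=Q-(e+\Pi)u+(u\cdot B)B-Ru-N\times B\,.
\end{gathered}
\end{equation}
Then $(u,B,\Pi,N,R,q)$ are global polynomial coordinates for $W$, with polynomial
inverse. On the set
\[
K=\{N=0,\ R=0,\ q=0\}
\]
the system \eqref{eq:lin} reduces to \eqref{eq:MHD}--\eqref{eq:energy}. Matrices
are measured in the Frobenius norm.

\begin{definition}\label{d:adm}
A pair $(u,B)$ is an \emph{admissible solution} on $[0,T[$ with datum $Z^0$ if it
is part of a bounded $K$-valued map $W$ which, extended by zero for $t<0$,
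satisfies $\div u=\div B=0$ and
\[
\dt B+\curl E=B^0\delta_{t=0},\quad \dt u+\div M=u^0\delta_{t=0},\quad
\dt e+\div Q\le\tfrac12|Z^0|^2\delta_{t=0}
\]
as distributions on $\{t<T\}$.
\end{definition}

\subsection{Reduction to subsolutions}

\begin{definition}\label{d:sub}
A \emph{subsolution} with \emph{turbulent zone} $\Omega$, a nonempty open subset
of space-time, is a bounded solution $W$ of \eqref{eq:lin} such that
\begin{itemize}
\item[(i)] $W\in K$ a.e.\ outside $\Omega$;
\item[(ii)] on $\Omega$ the map $W$ is continuous, $E\cdot B=0$ and $R>2|N|\,\id$;
\item[(iii)] $\mu(W):=(|q|+|R|^{3/2})/\lambda_{\min}(R)$ is bounded on $\Omega$.
\end{itemize}
\end{definition}

Here $\lambda_{\min}$ is the least eigenvalue. Condition (iii) is automatic if
$R\ge c\,\id$ on $\Omega$ for a constant $c>0$. In describing turbulent zones we
shall ignore closed null sets. Subsolutions on consecutive time intervals can be
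glued if the traces of $(u,B)$ agree and $e$ does not jump upwards.

\begin{proposition}\label{p:CI}
Let $W$ be a subsolution. Then $W$ is a weak$^\star$ limit of bounded $K$-valued
maps $W^\sharp$ such that $W^\sharp-W$ vanishes outside $\Omega$ and, extended by
zero, solves the homogeneous system for all times. Infinitely many different
pairs $(u^\sharp,B^\sharp)$ occur.
\end{proposition}

In particular $W^\sharp$ has the same initial data and the same dissipation
$\dt e+\div Q$ as $W$.

\subsection{Approximate trajectories}
Let $U$ be either $\T^3$ or $\T^2\times]-1,1[$.

\begin{definition}\label{d:traj}
A \emph{$\delta$-trajectory} consists of smooth functions $(u,B,p,S,N)$ on
$[t_0,t_1]\times\overline U$, with $S$ symmetric and $S,N$ vanishing outside a
compact subset of $U$, such that $\div u=\div B=0$,
\begin{equation}\label{eq:traj}
\dt u+\div(u\otimes u-B\otimes B+S)+\nabla p=0,\qquad
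\dt B+\curl(B\times u+N)=0,
\end{equation}
and, at each time, $\int_U N\cdot B=0$ and $\int_U(|S|+|N|)\le\delta$.
\end{definition}

\begin{proposition}[Reconnection]\label{p:rec}
For all $\Lambda,\eps>0$ there is $\delta>0$ with the following property. Consider
a $\delta$-trajectory with $\sup_t\|B\|_{L^2(U)}^2\le2\Lambda$ and an open interval
$I\supset[t_0,t_1]$. Then there are bounded fields $B',N'$, continuous off a closed
null set and equal to $B,0$ outside a compact subset of $U$, and a nonnegative
$G\in C_c^\infty(I\times U)$, such that $B'=B$ at the times $t_0$ and $t_1$,
\begin{equation}\label{eq:far}
\div B'=0,\qquad \dt B'+\curl(B'\times u+N')=0,\qquad N'\cdot B'=0,
\end{equation}
$\sup_t\int_UG\le\eps$, and on $[t_0,t_1]\times U$
\begin{equation}\label{eq:G}
|B'-B|^2+\tfrac12\big||B'|^2-|B|^2\big|+3|S+B'\otimes B'-B\otimes B|+3|N'|\le G\,.
\end{equation}
\end{proposition}

\begin{remark}\label{r:recipe}
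In this situation we shall always take
\begin{equation}\label{eq:W}
W=\big(B',\ B'\times u+N',\ u,\ u\otimes u-B\otimes B+S+p\,\id,\ e,\ Q\big).
\end{equation}
It satisfies the first line of \eqref{eq:lin} and the orthogonality constraint. The
traceless part of $R$ is that of $S+B'\otimes B'-B\otimes B$. Hence \eqref{eq:G}
gives
\begin{equation}\label{eq:recipe}
e\ge\tfrac12(|u|^2+|B|^2)+G+c\quad\Longrightarrow\quad
R\ge\big(2|N'|+\tfrac23c\big)\id\,.
\end{equation}
Only $e$ and $Q$ then remain to be chosen.
\end{remark}

\begin{proposition}[Steering]\label{p:steer}
Let $h\ne0$ and $\Lambda,\delta>0$, and let $\cX$ be the set of smooth states with
$\He=h$ and $\En<\Lambda$. Any two elements of $\cX$ are joined by finitely many
consecutive $\delta$-trajectories with values in $\cX$.
\end{proposition}

\section{Proof of Proposition \ref{p:CI}}\label{s:CI}

\subsection{Functional set-up}
We follow the Baire category scheme of \cite{DS1}. To preserve $E\cdot B=0$ we
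perturb the electromagnetic field by pull-backs; related devices are used in
\cite{FLS1,EPP}. Identify $(B,E)$ with the two-form
$F=\iota_B(dx_1\wedge dx_2\wedge dx_3)+\sum_iE_i\,dx_i\wedge dt$. The first two
equations in \eqref{eq:lin} mean $dF=0$, and $E\cdot B=0$ means $F\wedge F=0$.
Write $W=(F,V)$ with $V=(u,M,e,Q)$. In this section all values $W$ lie in the cone
$\{F\wedge F=0\}$, and openness refers to this cone.

With a geometric constant $C_1$ to be fixed below, let
\[
\cO=\{R>2|N|\,\id,\quad |Z|+C_1\mu(W)<L,\quad|\Pi|+|R|<L\}\,.
\]
This set is open and bounded. For large $L$ it contains the values of the given
subsolution on $\Omega$. Cutting $\Omega$ along a grid, we may assume that it is a
bounded subset of $\R^4$.

For a covector $\zeta=(\zeta_0,\xi)$ with $\xi\ne0$ put
\[
\mathcal N(\zeta)=\{\bar V:\ \bar u\cdot\xi=0,\ \ \zeta_0\bar u+\bar M\xi=0,\ \
\zeta_0\bar e+\bar Q\cdot\xi=0\}\,.
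\]
This space has constant dimension and so depends continuously on $\zeta$. A
\emph{splitting} of $W$ is a pair
\begin{equation}\label{eq:split}
W_\pm=W+\tau_\pm(\zeta\wedge\iota_vF,\bar V),\qquad \tau_-<0<\tau_+,\quad
v\in\R^4,\quad\zeta(v)=0,\quad\bar V\in\mathcal N(\zeta),
\end{equation}
weighted so that its barycenter is $W$. Since
$F+\tau\zeta\wedge\iota_vF=(\id+\tau v\otimes\zeta)^*F$, the segment $[W_-,W_+]$
stays in the cone. Moreover $\iota_vF$ is constant along it, so $W_\pm$ is a
splitting of each of its interior points. A \emph{tree} is a finite iteration of
splittings.

Let $\cU\supset\cO$ be the set of roots of trees with all leaves in $\cO$. It is
bounded. It is open, because the parameters $(\zeta,v,\bar V,\tau_\pm)$ of a tree
can be kept fixed while the root varies. It contains the segment $[W_-,W_+]$ of a
splitting whenever it contains the endpoints. For $W\in\cU$ let $\mathcal D(W)$
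be the infimum, over trees in $\cU$ with root $W$, of the mean of $\dist(\cdot,K)$
over the leaves. Varying the root as before, we see that $\mathcal D$ is upper
semicontinuous.

\begin{lemma}[Geometric lemma]\label{l:geo}
For a suitable $C_1$, the function $\mathcal D$ vanishes on $\cU$.
\end{lemma}

Let $X_0$ be the set of continuous maps $\Omega\to\cU$ which differ from the given
subsolution by a solution of the homogeneous system with compact support in
$\Omega$.

\begin{lemma}[Localized waves]\label{l:waves}
Each element of $X_0$ is a weak $L^2$ limit of maps $W_n\in X_0$ with
$\int_\Omega\dist(W_n,K)\to0$.
\end{lemma}

Let $X$ be the weak $L^2$ closure of $X_0$, a compact metrizable space. The
inclusion of $X$ in $L^2$ with its strong topology is a pointwise limit of
continuous maps, namely mollifications. Its continuity points are therefore dense.
By Lemma \ref{l:waves} and a diagonal argument, each of them is $K$-valued a.e.
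This gives a sequence $W^\sharp$ converging weakly to $W$. If only finitely many
pairs $(u^\sharp,B^\sharp)$ occurred, then $e=\frac12|Z|^2$ would hold in the
limit, whereas $\tr R>0$ on $\Omega$. It remains to prove the two lemmas.

\subsection{Proof of Lemma \ref{l:geo}}
\emph{Step 1: limits of splittings.} Let $W$ be an interior point of $[W_-,W_+]$,
and suppose that for some $\zeta$ with $\xi\neq0$
\begin{equation}\label{eq:tang}
\zeta\wedge F_\pm=0,\qquad V_+-V_-\in\mathcal N(\zeta),\qquad
\mbox{and either } F\ne0\mbox{ or }F_+=F_-\,.
\end{equation}
We claim that $W_\pm$ is a limit of splittings of $W$ with the same weights. If
$F_+=F_-$, take $v=0$. Otherwise $F=\zeta\wedge\nu\neq0$ and
$F_+-F_-=\beta\wedge\zeta$. Choose $\beta'$ near $\beta$ with $\zeta,\nu,\beta'$
independent. For small $\kappa>0$ choose $v$ with $\zeta(v)=\beta'(v)=0$ and
$\nu(v)=-1/\kappa$. Then $\zeta'=\zeta+\kappa\beta'$ satisfies $\zeta'(v)=0$ and
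$\zeta'\wedge\iota_vF=\beta'\wedge\zeta$, and the claim follows from the continuity
of $\mathcal N$. Consequently, if $W_\pm\in\cU$, then $W\in\cU$ and
$\mathcal D(W)$ is at most the weighted mean of $\mathcal D(W_\pm)$.

\emph{Step 2: tangential discontinuities.} Let $w,b,B$ be orthogonal to $\xi\ne0$,
with $w\cdot b=0$. Let $\tau$ range over the two roots of $\tau^2=1+\gamma\tau$,
weighted so that $\tau,\tau^2,\tau^3$ have means $0,1,\gamma$. Note that
$|\tau|\le1+|\gamma|$. In the coordinates $(u,B,\Pi,N,R,q)$ consider the two points
\[
(u+\tau w,\ B+\tau b,\ \Pi',\ 0,\ R',\ q'+\tau y),\qquad\mbox{where }
(R'w+y)\cdot\xi=0\,.
\]
They satisfy the first two conditions in \eqref{eq:tang} for
$\zeta=(-u\cdot\xi,\xi)$. Indeed, at both points the magnetic field is orthogonal to
$\xi$ and $N=0$, which gives $\zeta\wedge F=0$, while the fluxes of momentum and energy
in the direction $\zeta$ are $(R'+\Pi'\id)\xi$ and $(\Pi'u+R'u+q')\cdot\xi$.
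Expanding \eqref{eq:defects}, and using $(b\times w)\times B=(B\cdot b)w-(B\cdot w)b$,
we find that their barycenter has coordinates $u$, $B$ and
\begin{equation}\label{eq:bary}
\begin{gathered}
\Pi=\Pi'-\tfrac23|b|^2,\qquad N=b\times w,\qquad
R=R'+w\otimes w-b\otimes b+\tfrac23|b|^2\id,\\
q=q'+\tfrac\gamma2(|w|^2+|b|^2)w\,.
\end{gathered}
\end{equation}

\emph{Step 3: conclusion.} Let $W\in\cO$ and $\lambda=\lambda_{\min}(R)$. If
$N\neq0$, then $F\ne0$ and $N\cdot B=0$. Apply Step 2 with $\xi=N$, $b\times w=N$,
$|w|^2=|b|^2=|N|$, $\gamma=0$ and $y=-R'w$, the primed quantities being determined
by \eqref{eq:bary}. At the two new points $N$ vanishes,
$R'\ge(\lambda-\frac53|N|)\id\ge\frac\lambda6\id$, $|R'|\le C|R|$, and the
$q$-coordinate is at most $|q|+C|R|^{3/2}$ in length.

For a point with $N=0$, let $\eta_i$ be an orthonormal eigenbasis of its
$R$-coordinate, with eigenvalues $\rho_i\geq\lambda/6$, and let $q_i$ be the
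components of its $q$-coordinate. Fix $0<\rho<\lambda/12$. For $i=1,2,3$ in turn
apply Step 2 with
\[
b=y=0,\qquad w=(\rho_i-\rho)^{1/2}\eta_i,\qquad\gamma=2q_i/|w|^3,
\]
and with $\xi$ orthogonal to $\eta_i$ and to the magnetic field. This is allowed
because $R'w$ is parallel to $\eta_i$. The last condition in \eqref{eq:tang} holds,
since $F_\pm=0$ if the magnetic field vanishes. The step replaces $(\rho_i,q_i)$ by
$(\rho,0)$ and moves $u$ by at most $|w|+2|q_i|/|w|^2$.

We end with points $(Z'',\Pi',0,\rho\,\id,0)$, where $|\Pi'-\Pi|\le|R|/3$ and
$|Z''-Z|\le C_1\mu(W)$ for a geometric constant $C_1$. At these points
$\mu=C\rho^{1/2}$. Hence they lie in $\cO$ for small $\rho$, and their distance from
$K$ tends to zero with $\rho$. By Step 1, $\mathcal D=0$ on $\cO$, and therefore on
$\cU$. \qed

\subsection{Proof of Lemma \ref{l:waves}}
Fix the parameters of a splitting, a cut-off $0\le\chi\le1$ supported in $\Omega$,
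and a smooth periodic function $f$ with $\tau_-\le f'\le\tau_+$ and
$f'\in\{\tau_-,\tau_+\}$ on most of the period. Write $z=(t,x)$ and
$\Phi_n(z)=z+n^{-1}\chi(z)f(n\zeta\cdot z)v$. If $F$ is continuous and closed and
$F\wedge F=0$, the same is true for $\Phi_n^*F$. This form equals $F$ outside the
support of $\chi$, and uniformly
\[
\Phi_n^*F=F+\chi f'(n\zeta\cdot z)\,\zeta\wedge\iota_vF+o(1)\,.
\]
There are also smooth solutions $\chi f'(n\zeta\cdot z)\bar V+O(1/n)$ of the
homogeneous equations for $V$, supported in the support of $\chi$. To get them, cut
off plane wave potentials in the following families of solutions, whose symbols
span $\mathcal N(\zeta)$:
\begin{gather*}
(u,M)=\big(\Delta\curl\phi,\ -\dt(\nabla\curl\phi+(\nabla\curl\phi)^T)\big),\\
M=(a\times\nabla)\otimes(a\times\nabla)\psi\quad(a\in\R^3),\qquad
(e,Q)=\div_{t,x}P\quad(P=-P^T).
\end{gather*}
Both perturbations tend weakly to zero.

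Suppose now that $W_0$ is the root of a tree in $\cU$ on whose leaves
$\dist(\cdot,K)$ has mean less than $\eps$. Then $W_0$ has a neighborhood with the
following property: an element of $X_0$ which maps an open set $\Omega'$ into that
neighborhood can be perturbed within $X_0$, inside $\Omega'$ and weakly as little as
we wish, so that the average of $\dist(\cdot,K)$ on $\Omega'$ is less than $\eps$.
This follows by induction on the depth of the tree. Indeed, apply the above
perturbation for the first splitting, with $\chi=1$ on most of $\Omega'$. The new
values are close to the compact segment $[W_-,W_+]\subset\cU$. They are close to
$W_\pm$ on two open sets whose proportions are as close as we wish to the weights,
and on these sets we use the induction hypothesis.

By Lemma \ref{l:geo} every $W_0\in\cU$ has such a neighborhood. Given an element of
$X_0$, we conclude by covering most of $\Omega$ with finitely many small disjoint
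cubes, each mapped into one of these neighborhoods. \qed

\section{Closed two-forms with vanishing square}\label{s:fill}

For a divergence-free field $V$ and a compactly supported field $a$, the change of
helicity from $V$ to $V+\curl a$ is
\[
\hh_V(a)=\int a\cdot(2V+\curl a)\,.
\]
Integration by parts gives $\hh_V(a+b)=\hh_V(a)+\hh_{V+\curl a}(b)$. If $D$ is a
ball, $2D$ denotes the concentric ball of twice the radius.

\begin{lemma}[Elementary move]\label{l:move}
Let $D$ be a ball of radius $r$, $V$ a smooth divergence-free field, and
$a\in C_c^\infty(D)$ with $\hh_V(a)=0$. Assume $|V|,|V+\curl a|\le m$ on $2D$. For
every $\tau>0$ there are fields $B,E$, smooth off a closed null set and defined for
$0\le t\le\tau$, with
\[
\div B=0,\qquad\dt B+\curl E=0,\qquad E\cdot B=0,
\]
such that $B=V$ near $t=0$, $B=V+\curl a$ near $t=\tau$, and $(B,E)=(V,0)$ outside
$2D$. On $2D$ they satisfy $|B|\le Cm$ and $|E|\le Cmr/\tau$, with $C$ a geometric
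constant.
\end{lemma}

This is a consequence of the following extension result, in which $\Sigma$ is the
round three-sphere.

\begin{lemma}\label{l:fill}
Let $A_0$ be a smooth one-form on $\Sigma$ with $|A_0|,|dA_0|\le1$ and
$\int_\Sigma A_0\wedge dA_0=0$. There is a smooth one-form $A$ on
$\Sigma\times\{0<s\le1\}$, vanishing near $s=1$, such that
\[
dA\wedge dA=0,\qquad |dA|\le C,\qquad|A-A_0|\le Cs,
\]
with $C$ a geometric constant.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:move}]
By scaling, let $m=1$, let $D$ be the unit ball, and let the time interval be
$[-3,3]$. Take a smooth $\vartheta(t)$ equal to $0$ for $t\le-1$ and to $1$ for
$t\ge1$. Let $F_0$ be the closed form given by
$(V+\vartheta\curl a,-\vartheta'a)$. Its electric part is supported in the open
space-time ball $\mathcal B$ of radius $2$. Hence $|F_0|\le1$ on
$\partial\mathcal B$, and the restriction of $F_0$ to this sphere has a smooth
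primitive $A_0$ bounded by a geometric constant, given by the Biot--Savart
operator. By Stokes' theorem
$\int A_0\wedge dA_0=\int_{\mathcal B}F_0\wedge F_0=\pm\hh_V(a)=0$.

Apply Lemma \ref{l:fill}, after dividing by a constant, with $s$ the distance from
$\partial\mathcal B$. Extend $A$ by zero for $s\geq1$, and replace $F_0$ by $dA$ in
$\mathcal B$. The new form is closed, since for each test one-form $\phi$
\[
\int_{\mathcal B}dA\wedge d\phi=\lim_{s\to0}\int_{\Sigma\times\{s\}}A\wedge d\phi
=\int_{\partial\mathcal B}A_0\wedge d\phi=\int_{\mathcal B}F_0\wedge d\phi\,.\qedhere
\]
\end{proof}

To prove Lemma \ref{l:fill} we approximate $dA_0$ by multiples of pull-backs of the
area form of $S^2$, that is, by spherical Clebsch variables \cite{KM,CKPS}.
Consecutive approximations are then joined by homotopies. The rounding of
obstruction cochains which controls these homotopies comes from quantitative
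topology \cite{CDMW}. Steps 1 and 2 below are a variant, for $S^2$, of Manin's
shadowing principle \cite{Man}, and dyadic chains of homotopies are used in
\cite{Be}.

\begin{proof}[Proof of Lemma \ref{l:fill}]
Let $\Sp\subset\mathbb C^2$ be the unit sphere and
$\lambda=\frac1{2\pi}{\rm Im}(\bar z\cdot dz)$, so that $\lambda(2\pi iz)=1$ and
$\int_\Sp\lambda\wedge d\lambda=1$. Call a form on $\Sp$ \emph{basic} if it is pulled
back from $S^2$ by the Hopf map. The form $d\lambda$ is basic.

Identify $\Sigma$ with $\partial[-1,1]^4$ by radial projection. At \emph{level}
$k\geq0$ we divide it into cubes of side $2^{-k}$, multiply lengths by $2^k$, and put
$A_k=4^kA_0$. In the new metric $|dA_k|\le1$. For a Lipschitz map $\psi$ from a
subcomplex of $\Sigma$ or of $\Sigma\times[0,1]$ to $\Sp$, set
\[
D\psi=d\psi-2\pi iA_k\psi,\qquad
\theta_\psi=(\psi^*\lambda-A_k)\wedge(\psi^*d\lambda+dA_k)\,.
\]
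Since $\psi^*\lambda-A_k=\lambda(D\psi)$ and $d\lambda$ is basic,
\begin{equation}\label{eq:cov}
|\psi^*\lambda-A_k|\le C|D\psi|,\qquad|\psi^*d\lambda|\le C|D\psi|^2.
\end{equation}
The form $\theta_\psi$ is the pull-back, under the graph of $\psi$, of the closed form
$\lambda\wedge d\lambda-A_k\wedge dA_k+d(A_k\wedge\lambda)$ on $\Sigma\times\Sp$.
Therefore its integral over $\Sigma$, or over the boundary of a four-cell, is the
degree of $\psi$ there. Likewise, inserting a map of degree $n$ inside a three-cell
changes its integral over that cell by $n$.

We use the following extension principle. If $|D\psi|\le\ell$ on the boundary of
a cell, and $\psi$ is null-homotopic there, then $\psi$ extends to the cell with
$|D\psi|\le C(\ell)$. The topological hypothesis is automatic for cells of dimension
at most three, and in a three-cell we may also insert any degree $|n|\le\ell$. To
see this, use the Poincar\'e lemma to find $\varphi$ on the cell with
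$|A_k-d\varphi|\le C$. Then $e^{-2\pi i\varphi}\psi$ has Lipschitz constant at most
$C(\ell+1)$. By the Arzel\`a--Ascoli theorem it is joined by short geodesics to one
of finitely many null-homotopic Lipschitz maps. For each of these we fix a Lipschitz
extension which is constant on a smaller cube, where the degree can be inserted.

Call $\psi:\Sigma\to\Sp$ \emph{$\ell$-good at level $k$} if $|D\psi|\le\ell$ and there
is a real two-cochain $m$, with $|m|\le\ell$ on each face, such that
$\int_c\theta_\psi=m(\partial c)$ for every cube $c$.

\emph{Step 1: at each level there is a smooth $C$-good map $\psi_k$.}
Extending cell by cell gives $\psi$ with $|D\psi|\le C$. The numbers
$\int_c\theta_\psi$ have an integer sum. Since the dual graph is connected, they agree
modulo $\Z$ with $m(\partial c)$ for some real cochain $m$, and taking fractional
parts we may assume $|m|\le1$. The integers $m(\partial c)-\int_c\theta_\psi$ are
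bounded. Inserting them as degrees makes $\psi$ good. Now mollify and normalize
$\psi$ at a very small scale. This increases $\sup|D\psi|$ by at most one. Stokes'
theorem for the short geodesic homotopy shows that the new map is still good. At
level $0$ a constant map is $C$-good, because $A_0\wedge dA_0$ is bounded and has
integral zero. We take $\psi_0$ constant.

\emph{Step 2: two smooth $\ell$-good maps at the same level are smoothly homotopic
with $|D\psi|\le C(\ell)$ on $\Sigma\times[0,1]$.}
Extend the two maps to all cells of dimension at most three. By goodness, the degree
on $\partial(c\times[0,1])$ equals $m(\partial c)$ for a real two-cochain with
$|m|\le C(\ell)$. Regard $m$ as a flow with integer divergence on the dual graph. No
vertex meets exactly one edge with a noninteger value. So these edges, if there are
any, contain a cycle, and we add a circulation along it until the first value becomes
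an integer. Repeating this gives an integer cochain $m'$ with the same divergence and
$|m'-m|\le1$. On each $f\times[0,1]$, with $f$ a face, insert the degree $-m'(f)$.
All degrees now vanish, and the map extends to the four-cells. Finally make it
stationary near the two ends and smooth it relative to them.

\emph{Step 3: change of level.} Let $P(z)=(z_1^4,z_2^4)/|(z_1^4,z_2^4)|$. Since
$P(e^{i\varphi}z)=e^{4i\varphi}P(z)$, the form $\sigma=P^*\lambda-4\lambda$ is basic.
For the same reason $D(P\circ\psi_k)=dP(D\psi_k)$, where the left side is taken at
level $k+1$. Basic three-forms vanish, and a direct expansion gives
\[
\theta_{P\circ\psi_k}=16\,\theta_{\psi_k}
-4\,d\big[(\psi_k^*\lambda-A_k)\wedge\psi_k^*\sigma\big].
\]
The form in brackets is bounded. So the integrals of $\theta_{P\circ\psi_k}$ over the
cubes of level $k$ are the coboundary of a bounded cochain. Assign its value on each
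face to one of the four subfaces. The remaining discrepancies on the eight subcubes
of a cube are bounded and have sum zero, so they are accounted for by bounded values
on the interior faces. Thus $P\circ\psi_k$ is $C$-good at level $k+1$.

\emph{Step 4: conclusion.} At $s=2^{-k}$ put $A=4^{-k}\psi_k^*\lambda$. As $s$ decreases
through the first half of $[2^{-k-1},2^{-k}]$, let
$A=4^{-k-1}\psi_k^*(4\lambda+\vartheta(s)\sigma)$, where the cut-off $\vartheta$ goes from
$0$ to $1$ and $|\vartheta'|\le C2^k$. On the second half let $A=4^{-k-1}\Psi^*\lambda$,
where $\Psi$ is the homotopy of Step 2 from $P\circ\psi_k$ to $\psi_{k+1}$. In both
cases $dA$ is pulled back from $S^2\times\R$, so its square is zero. In the original
metric the covariant derivatives are $O(2^k)$. Hence \eqref{eq:cov} and the analogous
bounds for $\sigma,d\sigma$ give $|A-A_0|\le C2^{-k}$ and $|dA|\le C$.
\end{proof}

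\section{Proof of Proposition \ref{p:rec}}\label{s:rec}

Fix $\eta\in]0,1[$ and put $\delta=\eta^3$. Divide $[t_0,t_1]$ into intervals of a small
length $\tau$. Below, $C$ denotes geometric constants. The constants in $O(\cdot)$ may
depend on $\eta$ and on the trajectory, but not on $\tau$ or on the interval. For small
$\tau$, all modifications take place in a fixed compact subset of $U$.

\subsection{Lagrangian coordinates}
Consider one interval, say $[0,\tau]$, and let $X$ be the flow of $u$ with
$X(0,x)=x$. Pulling back the two-form of $(B,B\times u+N)$ by $(t,X)$ gives
\[
\hat B=(\nabla X)^{-1}B\circ X,\qquad\hat E=(\nabla X)^TN\circ X\,.
\]
Put $V=B(0,\cdot)$, $\hh=\hh_V$ and $a=-\int_0^\tau\hat E\,dt$. Then
$\hat B(\tau)=V+\curl a$, and $\hh(a)=0$ because $\int\hat E\cdot\hat B=\int N\cdot B=0$.
Define
\[
m=1+|V|,\qquad w=|N(0,\cdot)|+\eta^3,\qquad\rho=\frac{\tau w}{\eta m}\,.
\]
For small $\tau$ we have $|a|\le\tau w$ and $\nabla a=O(\tau)$. The function $\rho$ is
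comparable to $\tau$, and $m,w,\rho$ vary by a factor $1+O(\tau)$ on balls of radius
$O(\tau)$.

Choose a maximal disjoint family of balls with centers $x_j$ in the support of $a$ and
radii $\rho_j/8$. Here and below a subscript $j$ on $m,w,\rho$ means evaluation at
$x_j$. The concentric balls $D_j$ of radius $\rho_j$ carry a partition of unity
$\chi_j$ on the support of $a$, with $|\nabla\chi_j|\le C/\rho_j$. There are
$O(\tau^{-3})$ of them, and the balls $10D_j$ have overlap at most $C$.

The numbers $2\int\chi_ja\cdot V$ are $O(\tau^4)$, and their sum is
$-\int a\cdot\curl a=O(\tau^2)$. Order them by choosing, as long as possible, a term of
sign opposite to the current sum. Then all partial sums are $O(\tau^2)$. Put
$b_j=(\chi_1+\dots+\chi_j)a$. Since $ga\cdot\curl(ga)=g^2a\cdot\curl a$ for scalar $g$,
\begin{equation}\label{eq:bj}
\hh(b_j)=O(\tau^2),\qquad|\curl b_j|\le C\eta m\,.
\end{equation}

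\subsection{Transport of helicity}
We shall pass from the potential $0$ to the potential $a$ through potentials with
$\hh=0$, each differing from the previous one inside a ball. Each step is a move as in
Lemma \ref{l:move}. If its radius is $r$ and its bound is $\bar m\geq1$, we call
$\bar mr^4$ its \emph{cost} and $\bar m^2r^3$ its \emph{energy}.

For any potential $b$ and any ball $D$ of radius $r$ there is a \emph{packet}
$\phi\in C_c^\infty(D)$ with
\begin{equation}\label{eq:packet}
\hh(b+\phi)=0,\qquad|\curl\phi|\le C|\hh(b)|^{1/2}r^{-2}.
\end{equation}
Indeed, rescaling a fixed field or its mirror image gives $\phi_0\in C_c^\infty(D)$ with
$|\curl\phi_0|\le Cr^{-2}$ and $\int\phi_0\cdot\curl\phi_0=\pm1$, the sign being opposite
to that of $\hh(b)$. The quadratic equation $\hh(b+s\phi_0)=0$ then has a root with
$s^2\le|\hh(b)|$. We write $b^D=b+\phi$. If $D,D'$ intersect and have radii comparable to
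$r$, then $b^D\to b^{D'}$ is a move. If $|V+\curl b|\le m_0$ on the ball involved, with
$m_0\geq1$, then
\begin{equation}\label{eq:hop}
\mbox{cost}\le C(m_0r^4+|\hh(b)|^{1/2}r^2),\qquad
\mbox{energy}\le C(m_0^2r^3+|\hh(b)|/r)\,.
\end{equation}

Let $r_*=\tau^{7/4}$. The \emph{reservoir} $D_*$ is a ball of radius $r_*$, centered at one
of two fixed distinct points of $U$. We describe the passage from $b_{j-1}^{D_*}$ to
$b_j^{D_*}$.

If the center of $D_*$ lies in $10D_j$, we first carry the packet to the other point by
$O(1/r_*)$ moves of radius comparable to $r_*$. By \eqref{eq:bj} and \eqref{eq:hop},
these have total cost $O(\tau r_*)$ and energies $O(\tau^{1/4})$. By the bounded overlap
this happens for at most $C$ indices $j$.

Now put $b=b_{j-1}^{D_*}+\chi_ja$. Since $|a|\le Cm_j\rho_j$ on $D_j$, we have
$|\hh(b)|\le Cm_j^2\rho_j^4=O(\tau^4)$. Perform the following moves.
\begin{itemize}
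\item[(1)] Pass from $b_{j-1}^{D_*}$ to $b^{D_j}$. The cost is at most $Cm_j\rho_j^4$.
\item[(2)] Halve the radius of the new packet repeatedly, until it is comparable to
$\tau^3$. The costs form a geometric series with sum at most $Cm_j\rho_j^4$.
\item[(3)] Carry this packet along a shortest path towards the center of $D_*$,
stopping at distance $4r_*$. This takes $O(\tau^{-3})$ moves of cost $O(\tau^8)$ each.
\item[(4)] Double its radius repeatedly, until it lies between $r_*/2$ and $r_*$. The
total cost is $O(\tau^2r_*^2)$.
\item[(5)] Pass to $b_j^{D_*}$ by one move in $5D_*$. All fields involved are
$O(\tau r_*^{-2})$, so the cost is $O(\tau r_*^2)=O(\tau^{9/2})$.
\end{itemize}
In (1)--(4) the doubled balls avoid $D_*$, and the energies are $O(\tau)$. In (5) the
energy is $O(\tau^{1/4})$. By \eqref{eq:packet} the reservoir is empty at the beginning
and at the end. The total cost $\Gamma$ of all moves satisfies
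\[
\Gamma\le C\sum_jm_j\rho_j^4+O(\tau^{3/2})
=\frac{C\tau}\eta\sum_jw_j\rho_j^3+O(\tau^{3/2})\le C\tau\eta^2
\]
for small $\tau$, because $\int_Uw\le C\eta^3$.

\subsection{Conclusion}
Divide $[0,\tau]$ among the moves in proportion to their costs, and apply Lemma
\ref{l:move} to each. (If $a=0$, keep $V$ fixed.) This gives a closed form
$(\hat B',\hat E')$ with vanishing square which joins $V$ to $\hat B(\tau)$. During a
move, $|\hat E'|$ is bounded by a multiple of the indicator function of a ball, with
integral at most $C\Gamma/\tau\le C\eta^2$. By \eqref{eq:bj} and $\hat B-V=O(\tau)$, the
function $|\hat B'-\hat B|^2$ is bounded by $C\eta^2(1+|V|^2)$ plus at most three
multiples of indicator functions of balls, each with integral $O(\tau^{1/4})$. These
account for the move itself, the packet and the reservoir.

Returning to Eulerian coordinates on each interval we obtain $B',N'$ satisfying
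\eqref{eq:far}. They are bounded, since there are finitely many moves. Recall that
$\nabla X=\id+O(\tau)$. Replace the indicator functions above by smooth bumps. Multiply
the majorant of each move by a time cut-off equal to one during that move, chosen so that
at most two cut-offs overlap, and by a fixed spatial cut-off. The sum is a function
$G_0\in C_c^\infty(I\times U)$ with
\[
|B'-B|^2+|N'|\le G_0,\qquad\sup_t\int_UG_0\le C\eta^2(1+\Lambda)\,.
\]
Both $\big||B'|^2-|B|^2\big|$ and $|B'\otimes B'-B\otimes B|$ are at most
$\eta|B|^2+2\eta^{-1}G_0$. So \eqref{eq:G} holds for
$G=C\eta^{-1}G_0+C\chi\,(\eta|B|^2+(|S|^2+\delta^2)^{1/2})$, where $B,S$ are extended
slightly in time and $\chi$ is a suitable cut-off. Finally
$\int_UG\le C\eta(1+\Lambda)\le\eps$ if $\eta$ is small. \qed

\section{Fan subsolutions}\label{s:fan}

In this section $Z^0=Z_\pm|x_3|^\alpha$ for $\pm x_3>0$. We assume that $Z^0$ is not
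smooth and that one of the following holds:
\begin{itemize}
\item[(a)] $0\le\alpha<1$ and $u^0,B^0$ are horizontal;
\item[(b)] $\alpha=0$, $B^0_3$ is a constant $\beta\ne0$, and $u^0-\sigma B^0$ is a
constant horizontal vector for some $\sigma\in\{-1,1\}$.
\end{itemize}
Case (b) is an Alfv\'en discontinuity in its rest frame. In both cases $Z^0$ is a steady
solution with $\Pi=0$ and with equality in \eqref{eq:energy}. (In case (b) the vertical
energy flux is the constant $\frac12\sigma\beta|u^0-\sigma B^0|^2$.) Let $W^0$ be the
corresponding $K$-valued map, with energy density $e^0$ and flux $Q^0$.

\begin{lemma}\label{l:profile}
There are horizontal Lipschitz fields $v,a$ of one variable, with compact support in
$]-1,1[$, such that $\mathbf Z=Z^0+(v',e_3\times a')$ is smooth and
\[
\frac12\int_\R(|\mathbf Z|^2-|Z^0|^2)=-3\gamma<0\,.
\]
In case (a) moreover $\int_\R a\cdot(2B^0+e_3\times a')=0$. In case (b),
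$v'=\sigma e_3\times a'$.
\end{lemma}

\begin{proof}
In case (b), mollify $Z^0$ with an even nonnegative kernel.

In case (a) there is a test pair $(v_1,a_1)$ with $\int a_1\cdot B^0=0$ and
$\int Z^0\cdot(v_1',e_3\times a_1')=-1$. Otherwise, on $]-1,1[$, $u^0$ would be constant
and $e_3\times(B^0)'$ a constant multiple of $B^0$, so that $Z^0$ would be smooth.
Mollifying a primitive of $Z^0$, and cutting off the difference, gives pairs
$(v_\eps,a_\eps)\to0$ in $H^1$ which make the profile smooth. Consider
\[
(v,a)=(v_\eps,a_\eps)+s(v_1,a_1)+(0,s'a_2)\,.
\]
If $B^0=0$, take all the $a$'s equal to zero. Otherwise take a test field $a_2$ with
$\int a_2\cdot B^0=1$. The helicity condition is then a quadratic equation for $s'$, with
a solution $s'=O(s^2)+o_\eps(1)$. The change of energy is $-s+O(s^2)+o_\eps(1)$. Choose
first $s>0$ and then $\eps$ small.
\end{proof}

For $\kappa>0$ let $s(t)=((1-\alpha)\kappa t)^{1/(1-\alpha)}$, so that
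$\dot s=\kappa s^\alpha$, and put
\[
Z(t,x)=s^\alpha\mathbf Z(x_3/s),\qquad\Omega=\{t>0,\ |x_3|<8s(t)\}\,.
\]

\begin{proposition}\label{p:fan}
For all small $\kappa$ there is a subsolution on $\R\times\R^3$ with turbulent zone
$\Omega$, equal to $W^0$ outside $\Omega$, such that
\begin{equation}\label{eq:diss}
\dt e+\div Q=-\gamma\kappa(1+2\alpha)s^{3\alpha}\,\mathbf 1_{t>0}\,\delta_{x_3=0}\,.
\end{equation}
If $\alpha>0$, the bounds in Definition \ref{d:sub} are meant for bounded $t$ and $x_3$.
The subsolution is $1$-periodic in $x_1,x_2$ as long as $s\le1/8$. Whenever $s$ is a
power of $2$, its velocity and magnetic field are given by $Z$. On $\Omega$ we have
$e\ge\frac12|Z|^2+\frac\gamma{16}s^{2\alpha}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the trajectory.} Let $(Lf)(y)=(1+\alpha)f(y)-yf'(y)$. The fields $Lv$ and
$La$ are smooth, since $v,a$ differ from smooth functions by functions homogeneous of
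degree $1+\alpha$. Evaluating them at $x_3/s$, set
\[
S=-\kappa s^{2\alpha}(Lv\otimes e_3+e_3\otimes Lv),\qquad N=-\kappa s^{2\alpha}La,
\qquad p=0\,.
\]
In both cases $\div(u\otimes u-B\otimes B)=0$ and $\curl(B\times u)=0$, so
\eqref{eq:traj} holds. In case (a) the potential $s^{1+\alpha}a(x_3/s)$ of $B-B^0$
causes no change of helicity. Differentiating this identity in time gives
$\int N\cdot B\,dx_3=0$. In case (b) we replace $N$ by $N-\beta^{-1}(N\cdot B)e_3$, which
has the same curl and is orthogonal to $B$. Thus, for $\frac14\le s\le\frac12$, we have
an $O(\kappa)$-trajectory on $U=\T^2\times]-1,1[$, with $B$ bounded independently of
$\kappa$.

\emph{Step 2: reconnection at all scales.} Given $\eps>0$, for small $\kappa$ Proposition
\ref{p:rec} provides $B',N',G$, with $G$ supported in $\{\frac18<s<1,\ |x_3|<1\}$. For
$k\in\Z$ let $\mathcal T_k(t,x)=(2^{k(1-\alpha)}t,2^kx)$. Then $s\circ\mathcal T_k=2^ks$ and
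$Z=2^{-k\alpha}Z\circ\mathcal T_k$. On $\{\frac14\le2^ks\le\frac12\}$ we use the fields
$2^{-k\alpha}B'\circ\mathcal T_k$ and $4^{-k\alpha}N'\circ\mathcal T_k$. Their traces match, so
\eqref{eq:far} holds for all $t>0$. Also \eqref{eq:G} holds with
\[
\tilde G=\sum_kG_k,\qquad G_k=4^{-k\alpha}G\circ\mathcal T_k\,.
\]
At each time at most three terms are nonzero, and they satisfy $2^{-k}<8s$. Hence
$\tilde G$ is supported in $\Omega$. Denoting the horizontal mean by $\langle\cdot\rangle$,
we have
\[
\int\langle\tilde G\rangle\,dx_3\le3\eps(8s)^{1+2\alpha}\le\gamma s^{1+2\alpha}
\]
for a suitable choice of $\eps$.

\emph{Step 3: the energy balance.} Put $e=\frac12|Z|^2+\tilde G+c(t)\mathbf 1_\Omega$, where
\[
16\,s\,c(t)=2\gamma s^{1+2\alpha}-\int\langle\tilde G\rangle\,dx_3\ \ge\ \gamma s^{1+2\alpha}.
\]
The function $\Phi(t,x_3)=\int_{-\infty}^{x_3}\langle e-e^0\rangle$ is locally Lipschitz for
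$t>0$. It equals $0$ below $\Omega$ and $-\gamma s^{1+2\alpha}$ above $\Omega$. With
$\nabla_{\rm h}$ and $\Delta_{\rm h}$ acting on periodic functions of $(x_1,x_2)$, define
\[
Q=Q^0-\sum_k\nabla_{\rm h}\Delta_{\rm h}^{-1}\dt\big(G_k-\langle G_k\rangle\big)
-\dt\big(\Phi+\gamma s^{1+2\alpha}\mathbf 1_{x_3>0}\big)e_3\,.
\]
Then $Q=Q^0$ outside $\Omega$, and \eqref{eq:diss} holds for $t>0$.

Define $W$ by \eqref{eq:W} for $t>0$ and by $W^0$ for $t\le0$. It is bounded on the part
of $\Omega$ where $\frac14\le s\le\frac12$, and all its components scale under
$\mathcal T_k$. So on $\Omega$ the velocity and the magnetic field are $O(s^\alpha)$, the
quantities $E,M,e,R$ are $O(s^{2\alpha})$, and $Q,q$ are $O(s^{3\alpha})$. By
\eqref{eq:recipe}, $R\ge(2|N'|+\frac\gamma{24}s^{2\alpha})\id$, whence
$\mu(W)=O(s^\alpha)$. Finally $W(t)\to W^0$ in $L^1_{loc}$ as $t\downarrow0$, so that
\eqref{eq:lin} and \eqref{eq:diss} hold across $t=0$.
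\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Admissibility is invariant under Galilean transformations, so we may assume $u^0_3=0$.
If $\beta=B_3^0$ vanishes, apply Proposition \ref{p:fan} in case (a) with $\alpha=0$, and
then Proposition \ref{p:CI}.

If $\beta\ne0$, there is a piecewise constant solution with $\Pi=0$ in which the
horizontal part of $u+\sigma B$ travels with speed $-\sigma\beta$, for $\sigma=\pm1$. It has
one or two discontinuities, each of type (b) in its rest frame. Apply Propositions
\ref{p:fan} and \ref{p:CI} in those frames, with $8\kappa<|\beta|$. The resulting solutions
differ from the piecewise constant one only in disjoint wedges, and can therefore be
combined. In both cases the dissipation is given by \eqref{eq:diss} with $\alpha=0$.
\end{proof}

\section{Proof of Proposition \ref{p:steer}}\label{s:steer}

We combine a damping feedback with time reversal, a classical strategy in control theory
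(cf.\ \cite{JQ}). The difficulty is that the feedback must be small in $L^1$ at every time
and still prevent a loss of compactness. In this section $\|\cdot\|$ is the norm of
$L^2(\T^3)$, $Du$ is the symmetric part of $\nabla u$, $J=\curl B$, and $C$ depends only on
$h$ and $\Lambda$. We give $\cX$ the $L^2$ topology.

A \emph{weak $\delta$-trajectory} is a curve of states $Z\in C([0,T];L^2)$ with $B$ bounded,
$\He(B)=h$ and $\En(Z)<\Lambda$, which solves \eqref{eq:traj} in distributions. Here, for
a.e.\ $t$, we require that $S(t)$ is a measure of mass at most $\delta$ and that
$\|N(t)\|\le\delta$.

\begin{lemma}\label{l:smooth}
If $Z$ is a weak $\delta$-trajectory, any two elements of $\cX$ sufficiently close to $Z(0)$
and $Z(T)$, respectively, are joined by a $C\delta$-trajectory in $\cX$.
\end{lemma}

\begin{proof}
Mollify at scale $\ell$ in space and forward in time, obtaining fields on $[0,T-\ell]$. Add
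the affine function of time which makes the endpoints equal to the given ones, and call the
result $\tilde Z$. We write $o(1)$ for quantities which tend to zero, uniformly in $t$, with
$\ell$ and with the distances of the endpoints. The time derivative of the affine term is the
divergence of a symmetric matrix, respectively the curl of a vector, which is $o(1)$ in
$L^2$.

We have $\|\tilde Z-Z\|=o(1)$. Also $B\times u\in C([0,T];L^2)$, since $B$ is bounded. Hence
the momentum equation holds with a stress of $L^1$ norm at most $\delta+o(1)$, and
$\dt\tilde B+\curl\tilde E=0$ with $\|\tilde E-B\times u\|\le\delta+o(1)$. It follows that
\[
\He(\tilde B)=h+o(1),\qquad
\Big|\frac d{dt}\He(\tilde B)\Big|=2\Big|\int\tilde E\cdot\tilde B\Big|\le C\delta+o(1)\,.
\]
Let $f(t)=(h/\He(\tilde B))^{1/2}$. Then $f=1+o(1)$, $|f'|\le C\delta+o(1)$, and $f=1$ at the
endpoints. Replace $(\tilde B,\tilde E)$ by $(f\tilde B,\ f\tilde E-f'\curl^{-1}\tilde B)$. The
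resulting $S$ and $N$ have $L^1$ norms at most $C\delta+o(1)$, and the energy stays below
$\Lambda$. The helicity is now constant, which is the condition $\int N\cdot B=0$.
\end{proof}

\begin{lemma}\label{l:damp}
For $Z^0\in\cX$ and $\delta>0$ there is a curve $Z$ starting at $Z^0$ which is a weak
$\delta$-trajectory on every $[0,T]$, and there are times $t_i\to\infty$ such that
$Z(t_i)\to(0,Y)\in\cX$ in $L^2$, where $\curl Y=\lambda Y$ for some $\lambda\in\R$.
\end{lemma}

\begin{proof}
\emph{Step 1: the feedback.} Let $\He(B)=h$ and $\|B\|^2\le2\Lambda$. Put
$g=\min_\lambda\|J-\lambda B\|$, with $g=\infty$ if $B\notin H^1$, and let $\lambda$ be the
minimizer. Since $\int(J-\lambda B)\cdot\curl^{-1}B=\|B\|^2-\lambda h$ and $h\neq0$,
\begin{equation}\label{eq:g}
|\lambda|+\|J\|\le C(1+g)\,.
\end{equation}
In particular $g$ is lower semicontinuous in $L^2$ on this set of fields.

Let $P_n$ be the orthogonal projection onto the divergence-free fields with Fourier modes
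$0<|k|\le n$. Choose an even integer $r$ such that $\|Du\|_{L^\infty}\le2\|Du\|_{L^r}$ on its
finite-dimensional range. Define
\begin{align*}
S&=-\delta\,\Psi^{1-r}|Du|^{r-2}Du,&\Psi&=(n^{-r}+\|Du\|_{L^r}^r)^{1/r},\\
N&=\nu(J-\lambda B),&\nu&=\delta(1+g^2)^{-1/2}.
\end{align*}
Then $\|S\|_{L^1}\le\delta$, $\|N\|\le\delta$ and $\int N\cdot B=0$. With datum $(P_nu^0,B^0)$ we
solve
\[
\dt u+P_n\div(u\otimes u-B\otimes B+S)=0,\qquad
\dt B+\curl(B\times u)=\nu\Delta B+\nu\lambda J\,.
\]
After the change of time $dt'=\nu\,dt$, this is an ordinary differential equation coupled with
a semilinear heat equation. So it has a local smooth solution.

\emph{Step 2: estimates.} The helicity is conserved, and
\begin{equation}\label{eq:damp}
\frac d{dt}\En(Z)=\int S:Du-\nu g^2
\le-\delta\Big(\frac12\|Du\|_{L^\infty}-\frac1n+\frac{g^2}{\sqrt{1+g^2}}\Big).
\end{equation}
The middle expression is nonpositive, so $\En(Z)\le\En(Z^0)$. By \eqref{eq:g} and
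\eqref{eq:damp}, the functions $\|Du\|_{L^\infty}$, $g$, $\|J\|$ and $\nu\lambda^2$ are bounded in
$L^1(0,T)$, uniformly in $n$. Absorbing $\nu\lambda J\cdot B$ into the diffusion we get
\[
\tfrac12(\dt+u\cdot\nabla-\nu\Delta)|B|^2\le(\|Du\|_{L^\infty}+\nu\lambda^2)|B|^2 .
\]
The maximum principle bounds $B$ on $[0,T]\times\T^3$, uniformly in $n$. In the same way
$\frac d{dt}\|B\|_{H^k}^2\le(C_{n,k}+2\nu\lambda^2)\|B\|^2_{H^k}$. So for fixed $n$ all norms stay
finite, $\nu$ stays away from zero on bounded intervals, and the solution is global.

\emph{Step 3: the limit $n\to\infty$.} The solutions are bounded in
$L^\infty L^2\cap L^1H^1$, and their time derivatives in $L^\infty H^{-3}$. A subsequence
converges in $C([0,T];H^{-1})$ for all $T$. By interpolation it converges in $L^2L^2$, and we
may assume convergence in $L^2$ at a.e.\ time. The limit $Z$ is weakly continuous, has helicity
$h$ and energy at most $\En(Z^0)$, and solves \eqref{eq:traj} with the weak$^\star$ limits of
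$S$ and $N$. Fatou's lemma gives
\begin{equation}\label{eq:total}
\int_0^\infty\Big(\frac12\|Du\|_{L^\infty}+\frac{g^2}{\sqrt{1+g^2}}\Big)dt\le\frac\Lambda\delta\,.
\end{equation}
For the spatial mollifications $Z_\ell$, the equations imply
\[
\Big|\frac d{dt}\En(Z_\ell)\Big|\le(2\Lambda+\delta)\|Du\|_{L^\infty}
+(\|B\|_{L^\infty}\|u\|+\delta)\|J\|\,.
\]
The right side is locally integrable and independent of $\ell$. Therefore $\En(Z)$ is continuous,
and $Z$ is strongly continuous in $L^2$.

By \eqref{eq:total} there are $t_i\to\infty$ along which $\|Du\|_{L^\infty}$ and $g$ tend to zero.
By \eqref{eq:g}, along a subsequence $\lambda$ converges and $B(t_i)$ converges strongly in $L^2$.
The limit $Y$ is an eigenfield of curl, hence smooth.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:steer}]
Write $Z\to Z'$ if finitely many consecutive $\delta$-trajectories in $\cX$ lead from $Z$ to $Z'$,
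and put $Z^*=(-u,B)$. Reversing time shows that $Z\to Z'$ implies $Z'^*\to Z^*$.

Apply Lemma \ref{l:damp} to $Z\in\cX$, with $\delta/C$ in place of $\delta$. The state $(0,Y)$ is
steady. So by Lemma \ref{l:smooth} all elements of $\cX$ near it lead to it. For large $i$, such
elements can be found arbitrarily close to the point of the curve at time $t_i$: mollify, and
rescale the magnetic field. A second application of Lemma \ref{l:smooth} gives
\begin{equation}\label{eq:open}
Z'\to(0,Y)\qquad\mbox{for all $Z'\in\cX$ in a neighborhood of $Z$.}
\end{equation}
In particular $Z\to(0,Y)\to Z^*$. Thus $Z\to Z^*$ for every $Z\in\cX$. If $Z\to Z'$, it follows that
$Z'\to Z'^*\to Z^*\to Z$. Hence $\to$ is an equivalence relation, and by \eqref{eq:open} its
classes are open.

It remains to see that $\cX$ is connected; without the energy bound this is observed in \cite{EPT}.
Let $h>0$, the other case being symmetric, and note that $\Lambda>\pi h$ if $\cX\neq\emptyset$. First
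contract $u$ to zero. The Taylor states $(0,Y)$ of helicity $h$ form a five-dimensional sphere. Pick
one with $\int B\cdot Y\ge0$. The quadratic form $\Lambda\He(\cdot)-\frac h2\|\cdot\|^2$ is positive at
$B$ and at $Y$, and its polarization at $(B,Y)$ equals
$(\frac\Lambda{2\pi}-\frac h2)\int B\cdot Y\ge0$. So it is positive on the segment $[B,Y]$. Rescaling
the points of the segment to helicity $h$ gives a path in $\cX$ from $(0,B)$ to $(0,Y)$.
\end{proof}

\section{Reachable states}\label{s:end}

\begin{lemma}\label{l:join}
Let $Z^a,Z^b$ be smooth states with the same helicity $h$, and let $\bar e$ be a number larger than
both energies. Assume either that $h\ne0$, or that $Z^a$ is steady and $Z^b=0$. Then on some
$[0,T]\times\T^3$ there is an everywhere turbulent subsolution which solves the homogeneous system,
joins $Z^a$ to $Z^b$, and has $\int e\,dx=\bar e$. The final value of $e$ is smooth and larger than
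$\frac12|Z^b|^2$. If $Z^a$ is steady, the initial value of $e$ can be any smooth function larger than
$\frac12|Z^a|^2$ with integral $\bar e$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ above both energies and $\eps>0$ with $\Lambda+3\eps<\bar e$. Take $\delta$ from
Proposition \ref{p:rec}. If $h\ne0$, Proposition \ref{p:steer} gives a chain $Z$ of
$\delta$-trajectories from $Z^a$ to $Z^b$ with energy below $\Lambda$. If $h=0$, then for large $T$ the
curve $Z=(1-t/T)Z^a$ is a $\delta$-trajectory, with $N=T^{-1}\curl^{-1}B^a$ and $\div S=T^{-1}u^a$.

Apply Proposition \ref{p:rec} to each piece, in such a way that at most two of the majorants are
nonzero at any time, and let $G$ be their sum. Put
\[
e=\tfrac12|Z|^2+G+c(t),\qquad Q=-\nabla\Delta^{-1}\dt e,
\]
where $c(t)\ge\eps$ is determined by $\int e\,dx=\bar e$. The function $e$ is continuous and piecewise
smooth in time, with values in $C^\infty(\T^3)$. So $Q$ is bounded, and Remark \ref{r:recipe} gives a
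subsolution. If $Z^a$ is steady, insert an initial time interval on which $Z=Z^a$ and $S=N=0$, and on
which $e$ passes linearly from the prescribed function to the one just constructed. Define $Q$ there
by the same formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reach}]
Since $Z^0$ is not smooth, its energy exceeds that of the Taylor states of helicity $h$. It therefore
suffices to reach a state $Z^1$ as in (ii), or the state $Z^1=0$ when $h=0$.

At each singular plane insert the fan of Proposition \ref{p:fan}, and stop it when $s=2^{-k}$. Let $k$
be so large that the slabs $\{|x_3-z_j|\le d\}$, $d=2^{3-k}<\frac12$, are disjoint and that
\eqref{eq:power} holds on them. After a fan has stopped, keep its smooth planar profile fixed, with
$S=N=0$. Lower $e$ on its slab to $\frac12|Z|^2+c$, for a small constant $c>0$, and take for $Q$ the
horizontal energy flux of the profile. When all fans have stopped we have a smooth steady state $Z^a$.
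By Lemma \ref{l:profile} its helicity is $h$, and $\En(Z^a)\to\En(Z^0)$ as $k\to\infty$. So we may
assume $\En(Z^a)>\En(Z^1)$.

Next we discard the excess energy in all slabs but one, say the one centered at $x_3=0$, and spread the
rest. Let $\ell(t)$ increase linearly from $d$ to $\frac12$, and set
\[
e=\tfrac12|Z^a|^2+\frac{cd}{\ell}\mathbf 1_{|x_3|<\ell},\qquad
Q=Q^a+\frac{cd\,\dot\ell\,x_3}{\ell^2}\mathbf 1_{|x_3|<\ell}\,e_3,
\]
where $Q^a$ is the energy flux of $Z^a$. Then $\dt e+\div Q=0$, and $R$ is uniformly positive in the
turbulent zone. At the end $e=\frac12|Z^a|^2+2cd$ on the whole torus.

Now Lemma \ref{l:join} leads to $Z^1$. At the final time we lower $e$ to $\frac12|Z^1|^2$ and continue
with the classical solution. Altogether we have a subsolution with datum $Z^0$, and Proposition
\ref{p:CI} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dense}]
Smooth states with nonzero helicity are dense. Let $Z^a$ be one of them, $Z^b$ a Taylor state with the
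same helicity $h$, and $\eps\in]0,1[$. Apply Lemma \ref{l:join} with $\bar e=\En(Z^a)+\eps$. By
\eqref{eq:G}, on a short initial interval the velocity and magnetic field of the subsolution are within
$2\sqrt\eps$ of $Z^a$ in $L^2$. Fix a solution $Z^\sharp$ given by Proposition \ref{p:CI}. Its energy is
$\bar e$ at a.e.\ time, so
\[
\|Z^\sharp(t)-Z^a\|_{L^2}^2=2\eps-2\int(Z^\sharp(t)-Z^a)\cdot Z^a\,.
\]
If $Z^\sharp$ is weakly close enough to the subsolution, the mean of the right side over that interval is
at most $3\eps+4\sqrt\eps\,\|Z^a\|_{L^2}$. Choose a Lebesgue point $t_0$ of $t\mapsto Z^\sharp(t)\in L^2$
at which this bound holds. Then $Z^\sharp(t_0)$ is a bounded state with energy $\bar e$. Its helicity is
$h$, because bounded solutions conserve helicity. Moreover $Z^\sharp$ is admissible on $[t_0,T[$ with
this datum.

The traces of $Z^\sharp$ and of its energy density at time $T$ are those of the subsolution. Since $Z^b$
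is steady, Lemma \ref{l:join} continues them by a subsolution to any smooth state $Z^1$ with helicity $h$
and energy less than $\bar e$. We conclude as in the previous proof, applying Proposition \ref{p:CI} only
for $t>T$. Hence $Z^\sharp(t_0)$ has both properties of Theorem \ref{t:reach}, and it tends to $Z^a$ as
$\eps\to0$.
\end{proof}

\end{document}
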